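\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\cA{\mathcal A}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\cR{\mathcal R}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\title{Reversible Finsler metrics\\ whose closed geodesics are not dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a closed manifold with a smooth reversible Finsler metric can
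contain an open set which no closed geodesic enters. There are examples in
every dimension $n\ge4$, arbitrarily $C^\infty$ close to Riemannian product
metrics. On $S^3\times S^3$ all closed geodesics can be confined to one fixed
real algebraic hypersurface.
\end{abstract}

\section{Introduction}

A Finsler metric on a closed manifold $M$ is a function $F:TM\to[0,\infty)$
which is smooth away from the zero section, and whose restriction to each
tangent space is a strongly convex, possibly asymmetric, norm. The metric is
\emph{reversible} if $F(-v)=F(v)$. Our subject is the set
\[
\cG(F)=\{x\in M\mid x\text{ lies on a nonconstant closed geodesic of }F\}.
\]

In 1973 Katok \cite{Katok} found irreversible metrics on spheres for which
$\cG(F)$ consists of finitely many circles; see also Ziller \cite{Ziller}.
Reversible metrics behave very differently. On $S^2$ they always have
infinitely many closed geodesics, by Bangert \cite{Bangert} and Franks
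\cite{Franks} in the Riemannian case and by \cite{DMMS} in general. The recent
preprints \cite{OAI}, \cite{finite} obtain the same conclusion for all
Riemannian metrics on closed manifolds of dimension at least two with finite
fundamental group.

Less is known about where these geodesics lie (see \cite[Ch.~10]{Berger} for
background). Weinstein \cite{Weinstein} showed that their tangent vectors need
not be dense in the unit tangent bundle. Density in $M$ itself is a much weaker
property, and the results about it are positive. Irie \cite{Irie} proved that
$\cG(F)$ is dense for a generic Riemannian metric on a closed surface. This has
been strengthened to equidistribution by Li and Staffa \cite{LiStaffa}, and to
density in the unit tangent bundle by Chen \cite{Chen} for generic Finsler
metrics and by Liu and Ures \cite{LiuUres} for generic Riemannian ones. In all
dimensions, Liokumovich and Staffa \cite{LS} proved generic density of
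stationary geodesic nets.

These theorems leave open whether genericity is needed: \emph{is $\cG(F)$ dense
in $M$ for every reversible metric $F$?} We will show that the answer is no in
all dimensions $n\ge4$. We know of no earlier reversible example, on any closed
manifold, in which $\cG(F)$ is not dense.

Like Katok, we perturb the Hamiltonian of a very symmetric metric by a function
which Poisson commutes with it. Katok adds a small multiple of an angular
momentum $I$, so that the geodesics precess at a constant irrational rate.
Three difficulties appear when one tries to do this reversibly.

The first is that $I$ is odd in the momenta. A smooth even function of $I$
causes no precession on $\{I=0\}$, and this set contains unit covectors over
every point of $M$. We therefore work on a product of two spheres and use the
size of the \emph{total} angular momentum $\mu$. This is an even function, and
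it generates a circle action, as in the work of Thimm \cite{Thimm} and
Guillemin and Sternberg \cite{GS}.

The second is that this function is singular where $\mu=0$, which again happens
over every point of $M$. However, at its singularities the two factors carry
momenta of equal size. If the ratio of the squared radii of the spheres is
irrational, then the corresponding geodesics are not closed to begin with, and
the perturbation can be switched off near them.

The third is that an ordinary cutoff introduces twist, and twist creates closed
orbits. We use a cutoff for which the rate of precession is a prescribed
function of the other frequencies of the motion. All resonances can then be
avoided by excluding countably many values of one parameter.

\subsection{The exceptional sets}
Closed geodesics survive near a hypersurface on which the precession
degenerates. Regard $S^3$ as the unit sphere of $\R^4=\C^2$, write
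$x_j=(u_j,v_j)$, and let $\xi=\diag(i,i\sqrt2)$. With $\la\cdot,\cdot\ra$
denoting the real inner product, let $Z_1\subset S^3\times S^3$ be the zero set
of
\begin{equation}\label{eq:Z1}
\la x_1,x_2\ra\;\la\xi x_1,x_2\ra\;
\im(u_1\bar v_1\bar u_2v_2)\;\im(u_1v_1\bar u_2\bar v_2).
\end{equation}
Fix a unit vector $e\in\R^3$, and let $Z_2\subset S^2\times S^2$ be the zero
set of
\begin{equation}\label{eq:Z2}
\la x_1,x_2\ra\;\la x_1,e\ra\;\det(x_1,x_2,e).
\end{equation}
Let $Z_3\subset(S^2)^6$ consist of those $(x_1,\dots,x_6)$ for which
$(x_i,x_j)\in Z_2$ for some $i\ne j$, or $\det(x_i,x_j,x_k)=0$ for some
distinct $i,j,k$. All three are proper real algebraic subsets. In particular
they are closed, nowhere dense, and of measure zero.

\subsection{Results}
Spheres carry their unit round metrics, and $T^d=\R^d/2\pi\Z^d$ is the flat
torus. Convergence of Finsler metrics means $C^\infty$ convergence on compact
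subsets of $TM$ which avoid the zero section.

\begin{theorem}\label{thm:1}
The product metric on $S^3\times S^3$ is a limit of reversible Finsler metrics
$F$ with $\cG(F)\subset Z_1$.
\end{theorem}

Thus the closed geodesics of a reversible metric can be nowhere dense. If one
allows a neighborhood of the exceptional set, then dimension four suffices.

\begin{theorem}\label{thm:2}
Let $d\ge0$, and let $U$ be any open neighborhood of $Z_2$. The product metric
on $T^d\times S^2\times S^2$ is a limit of reversible Finsler metrics $F$ with
$\cG(F)\subset T^d\times U$.
\end{theorem}

With more spheres the torus can be replaced by any manifold. The phenomenon
therefore occurs with every finitely presented fundamental group, and it does
not require an integrable geodesic flow.

\begin{theorem}\label{thm:3}
Let $N$ be a closed Riemannian manifold, and let $U$ be any open neighborhood
of $Z_3$. The product metric on $N\times(S^2)^6$ is a limit of reversible
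Finsler metrics $F$ with $\cG(F)\subset N\times U$.
\end{theorem}

Our perturbations are not quadratic in the momenta. We do not decide whether
there is a Riemannian example, nor whether there is a reversible example in
dimension two or three.

\bigskip
\centerline{\bf Contents}
\smallskip
\noindent 1. Introduction\\
2. Perturbation near the resonant directions\\
3. Rotations of products of spheres\\
4. Construction of the metrics\\
References

\section{Perturbation near the resonant directions}

\subsection{Metrics and Hamiltonians}\label{sec:ham}
Let $H_0:T^*M\to\R$ be the norm defined by a Riemannian metric, and consider
the compact shell
\[
\cA=\{z\in T^*M\mid \tfrac12\le H_0(z)\le2\}.
\]
A function is \emph{even} if it is invariant under $(x,p)\mapsto(x,-p)$. We say
that $z=(x,p)$ \emph{lies over} a set $K\subset M$ if $x\in K$. The Hamiltonian
vector field of a function $w$ is written $X_w$, and its flow $\phi_w^s$.

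If $H\in C^\infty(\cA)$ is even and $C^2$ close to $H_0$, then $H^{-1}(1)$
meets each fibre in a strongly convex hypersurface which is symmetric about the
origin. The support functions of these hypersurfaces form a reversible Finsler
metric $F_H$. Up to parametrization, the closed geodesics of $F_H$ are the
projections of the periodic orbits of $X_H$ on $H^{-1}(1)$. As $H\to H_0$ in
$C^\infty(\cA)$ the metrics $F_H$ converge to the given Riemannian metric.

\subsection{Actions and returns}\label{sec:actions}
For the rest of this section we assume that
\[
H_0=|a|,\qquad a=(a_1,\dots,a_r):T^*M\to[0,\infty)^r,
\]
where the squares $a_j^2$ are smooth, quadratic on the fibres, and Poisson
commute. The \emph{direction} of $z\in\cA$ is the point $a(z)/|a(z)|$ of
\[
S_+=S^{r-1}\cap[0,\infty)^r.
\]
For an open subset $V$ of $S_+$ let $\cA_V$ be the set of $z\in\cA$ with
direction in $V$.

Each $a_j$ is smooth where it is positive. For $t\in\R^r$ we write $\Phi^t(z)$
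for the point obtained from $z$ by applying the commuting flows
$\phi_{a_j}^{t_j}$. \emph{In this notation it is always assumed that $t_j=0$
whenever $a_j(z)=0$}, and the corresponding flow is omitted. Since $X_{a_j^2}$
vanishes where $a_j=0$, the orbit of $H_0$ through a point $z$ with direction
$\omega$ is $T\mapsto\Phi^{T\omega}(z)$.

Let $w\in C^\infty(\cA_V)$ Poisson commute with all $a_j^2$. Its flow preserves
the compact level sets of $a$. It is therefore complete, and it commutes with
$\Phi^t$.

\begin{definition}\label{def:detuning}
A pair $(s,t)\in(0,\infty)\times\R^r$ is a \emph{return of $w$ over $K$} if
\[
\Phi^t\phi_w^s(z)=z
\]
for some $z\in\cA_V$ which lies over $K$. We call $w$ a \emph{detuning over
$K$} if $w$ is even and has only countably many returns over $K$.
\end{definition}

\begin{proposition}\label{prop:main}
Let $K\subset M$. Assume that the directions of all closed geodesics of $H_0$
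which meet $K$ belong to a countable set $\cR\subset S_+$. Assume also that
each point of $\cR$ has a neighborhood $V$ such that $\cA_V$ carries a detuning
over $K$. Then there are even functions $H$, arbitrarily close to $H_0$ in
$C^\infty(\cA)$, for which no closed geodesic of $F_H$ meets $K$.
\end{proposition}

The proof needs two lemmas.

\subsection{Separating the resonances}
In the applications $\cR$ is dense in an arc. One can nevertheless treat its
points in separate groups.

\begin{lemma}\label{lem:bumps}
Let $\cR\subset S_+$ be countable, and let a neighborhood in $S_+$ of each of
its points be given. There is a finite or infinite sequence of smooth functions
$\beta_k\ge0$ on $S^{r-1}$, even in each coordinate, with the following
properties. Their supports are disjoint; the part of each support in $S_+$ lies
in one of the given neighborhoods; and at each point of $\cR$ some $\beta_k$ is
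positive.
\end{lemma}

\begin{proof}
The map $u(\omega)=(\omega_1^2,\dots,\omega_r^2)$ identifies $S_+$ with a
simplex. We choose Euclidean balls $B_k$ in this simplex whose closures are
disjoint and whose bounding spheres miss $u(\cR)$.

Enumerate $u(\cR)$, and let $u_k$ be its first point outside
$B_1\cup\dots\cup B_{k-1}$. This point is also outside the closures of these
balls. Let $B_k$ be the open ball with center $u_k$ and radius $\delta_k$,
where $\delta_k$ is so small that the closed ball misses the earlier ones and
lies in the given neighborhood of $u_k$. By avoiding countably many values of
$\delta_k$ we ensure that the bounding sphere misses $u(\cR)$. The balls so
obtained cover $u(\cR)$. Set
\[
\beta_k(\omega)=\exp\bigl(-1/(\delta_k^2-|u(\omega)-u_k|^2)\bigr)
\]
if $u(\omega)\in B_k$, and $\beta_k(\omega)=0$ otherwise.
\end{proof}

\subsection{The cutoff}
Let $\beta\ge0$ be a smooth function on $S^{r-1}$ which is even in each
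coordinate. For $a\in\R^r$ and $v\in\R$ define
\begin{equation}\label{eq:G}
G(a,v)=\max_{|\omega|=1}\bigl\{\la a,\omega\ra+v\beta(\omega)\bigr\}.
\end{equation}
This is Hopf's formula \cite{Hopf} for the Hamilton--Jacobi equation
$\partial_vG=\beta(\nabla_aG)$ with initial value $G(a,0)=|a|$.

\begin{lemma}\label{lem:G}
There is a $\delta>0$ such that the following hold for $\frac14<|a|<4$ and
$|v|<\delta$.
\begin{enumerate}
\item[(i)] The maximum in \eqref{eq:G} is attained at a unique point
$\omega=\omega(a,v)$. The function $G$ is smooth, and
\[
\nabla_aG=\omega,\qquad \partial_vG=\beta(\omega).
\]
\item[(ii)] $G$ is a smooth function of $(a_1^2,\dots,a_r^2,v)$, and
$\omega_j=0$ if $a_j=0$.
\item[(iii)] $\beta(\omega(a,v))=0$ if and only if $\beta(a/|a|)=0$. In this
case $\omega(a,v)=a/|a|$ and $G(a,v)=|a|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The only critical point of $\omega\mapsto\la a,\omega\ra$ in the cap
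$\{\la a,\omega\ra\ge|a|/2\}$ is its nondegenerate maximum $a/|a|$. For small
$|v|$, uniformly in $a$, the function in \eqref{eq:G} therefore has exactly one
critical point in this cap. That point is its global maximum and is
nondegenerate. It depends smoothly on $(a,v)$ by the Implicit Function Theorem,
and differentiation of \eqref{eq:G} gives (i).

Since $\beta$ is even in each coordinate, $G$ is even in each $a_j$. Hence
$\partial G/\partial a_j$ vanishes at $a_j=0$, and (ii) follows from Whitney's
theorem \cite{Whitney} that a smooth function which is even in one of its
variables is a smooth function of the square of that variable and of the
remaining ones.

Every zero of $\beta$ is a critical point of $\beta$. So if $\beta(a/|a|)=0$,
then $a/|a|$ is a critical point of the function in \eqref{eq:G}, and it must
equal $\omega(a,v)$. If $\beta(\omega(a,v))=0$, then $\omega(a,v)$ is a
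critical point of $\la a,\cdot\ra$ in the cap, and it must equal $a/|a|$. This
proves (iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
Apply Lemma \ref{lem:bumps} to the neighborhoods in the hypothesis. For each
$k$ we get a function $\beta_k$ and a detuning $w_k$ on some $\cA_{V_k}$, where
$V_k$ contains the part of the support of $\beta_k$ in $S_+$. After shrinking
$V_k$ we may assume that $w_k$ is bounded. Let $G_k$ be the function
\eqref{eq:G} which belongs to $\beta_k$. For small $\eps_k>0$ put
\[
D_k=G_k(a,\eps_kw_k)-|a|\quad\text{on }\cA_{V_k}.
\]
By Lemma \ref{lem:G} this function is smooth and even, and both $D_k$ and
$dD_k$ vanish wherever $\beta_k(a/|a|)=0$. We extend it by zero to $\cA$. It
tends to zero in $C^\infty(\cA)$ as $\eps_k\to0$.

Given $\ell\ge2$ and a small $\eta>0$, choose $\eps_k$ such that
$\|D_k\|_{C^{\ell+k}}\le2^{-k}\eta$, and such that
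\begin{equation}\label{eq:eps}
\eps_k\,|t|\,\beta_k(t/|t|)\ne s
\end{equation}
for all returns $(s,t)$ of $w_k$ over $K$ with $t\ne0$. Since $s>0$, each
return excludes at most one value of $\eps_k$, so this choice is possible. The
function
\[
H=H_0+\sum_{k\ge1}D_k
\]
is smooth and even, it is within $\eta$ of $H_0$ in $C^\ell$, and it Poisson
commutes with all $a_j^2$.

Suppose that $z$ lies over $K$ and has period $T>0$ for $X_H$. The vector $a$
is constant along the orbit of $z$. If all $\beta_k(a/|a|)$ vanish, then
$dH=dH_0$ along this orbit, which is therefore a closed geodesic of $H_0$. Its
direction belongs to $\cR$, and this contradicts the choice of the $\beta_k$.

Hence $\beta_k(a/|a|)>0$ for one $k$, and $H=G_k(a,\eps_kw_k)$ near the orbit.
By Lemma \ref{lem:G},
\[
X_H=\sum_{a_j>0}\omega_jX_{a_j}+\eps_k\beta_k(\omega)X_{w_k},
\qquad \omega=\omega(a,\eps_kw_k),
\]
with $\beta_k(\omega)>0$. Both $a$ and $w_k$ are conserved, so the unit vector
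$\omega$ is constant along the orbit. It follows that
\[
s=\eps_kT\beta_k(\omega),\qquad t=T\omega
\]
is a return of $w_k$ over $K$. This contradicts \eqref{eq:eps}.\hfill$\square$

\section{Rotations of products of spheres}

\subsection{Angular momenta}
We write a covector of a product of unit spheres $S^m\subset\R^{m+1}$ as
$z=(x_1,p_1,x_2,p_2,\dots)$, with $|x_j|=1$ and $p_j\perp x_j$. Set
\[
J_j=|p_j|,\qquad \mu_j=x_j\wedge p_j\in\mathfrak{so}(m+1).
\]
Where $J_j>0$, the Hamiltonian flow $\phi_j^\tau$ of $J_j$ rotates $(x_j,p_j)$
through the angle $\tau$ in the oriented plane of $\mu_j$. As before, the
notation $\phi_j^{\tau_j}$ includes the assumption that $\tau_j=0$ if $J_j=0$.

The group $\mathrm{SO}(m+1)$ acts simultaneously on any chosen set of factors,
and the moment map $\mu$ of this action is the sum of the corresponding
$\mu_j$. Functions of $\mu$ Poisson commute with all $J_j^2$. If $\psi$ is
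invariant under conjugation, then the flow of $\psi(\mu)$ preserves $\mu$, and
it moves $z$ by the one-parameter group which $\nabla\psi(\mu(z))$ generates
\cite{GS}.

For two factors we will have to solve the equation
\begin{equation}\label{eq:return}
\phi_1^{\tau_1}\phi_2^{\tau_2}(gz)=z,\qquad g\in\mathrm{SO}(m+1).
\end{equation}
It implies that
\begin{equation}\label{eq:fixed}
\text{$g$ preserves $\mu_1$ and $\mu_2$, and $gx_j=x_j$ if $\mu_j=0$.}
\end{equation}

\subsection{Two 2-spheres}\label{sec:two2}
For $m=2$ we identify $\mu_j$ with $x_j\times p_j\in\R^3$. We denote the
rotation through the angle $s$ about a nonzero vector $n$ by $R_n(s)$. It is
convenient to put
\[
y_j=\mu_j\ \text{ if }\mu_j\ne0,\qquad y_j=x_j\ \text{ if }\mu_j=0.
\]
Then \eqref{eq:fixed} says that $g$ fixes $y_1$ and $y_2$. Note that
\begin{equation}\label{eq:y}
\text{$y_j$ is nonzero, and either orthogonal or equal to $x_j$.}
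\end{equation}

Let $\mu=\mu_1+\mu_2$ and $I=\la\mu,e\ra$. For a smooth even function
$f:\R\to\R$ consider
\begin{equation}\label{eq:w2}
w=|\mu|+f(I).
\end{equation}
This function is even, and it is smooth where $J_1\ne J_2$, because
$|\mu|\ge|J_1-J_2|$. Its two terms Poisson commute with each other and with
$I$, so that
\begin{equation}\label{eq:g2}
R_e(h)\phi_w^s(z)=gz,\qquad g=R_e\bigl(h+f'(I)s\bigr)R_\mu(s),
\end{equation}
for all $h,s\in\R$. Here $\mu$ and $I$ are evaluated at $z$.

\begin{lemma}\label{lem:two2}
Let $K\subset(S^2\times S^2)\setminus Z_2$ be compact, and let $\delta>0$. One
can choose $f$ so that the following holds. If $z$ lies over $K$, if
$|J_1-J_2|>\delta$, and if
\[
\phi_1^{\tau_1}\phi_2^{\tau_2}R_e(h)\phi_w^s(z)=z,
\]
then $s$, $\tau_1$ and $\tau_2$ belong to $\Q h+\Q\pi$.
\end{lemma}

\begin{proof}
Choose $\eta\in(0,1)$ with $|\det(x_1,x_2,e)|\ge\eta$ on $K$, and let
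$f(I)=|I|$ for $|I|\ge\delta\eta$. The rotation $g$ in \eqref{eq:g2} satisfies
\eqref{eq:return}. It therefore fixes $y_1$, $y_2$ and $\mu$.

\smallskip\noindent\emph{Case 1: $y_1$ and $y_2$ are linearly independent.}
Then $g=1$, and hence $\tau_1,\tau_2\in2\pi\Z$. If $\mu$ is not parallel to
$e$, the two factors of $g$ are rotations about different axes. Both must be
trivial, so $s\in2\pi\Z$. If $\mu$ is parallel to $e$, then
$|I|=|\mu|>\delta$ and $f'(I)$ is the sign of $I$. Thus $g=R_\mu(2s\pm h)$, and
$2s\pm h\in2\pi\Z$ for one choice of sign.

\smallskip\noindent\emph{Case 2: $y_1$ and $y_2$ are parallel.}
At least one $\mu_j$ is nonzero. If the other one vanished, we would have
$x_1\perp x_2$, which \eqref{eq:Z2} excludes. So both are nonzero, and
$\mu_1$, $\mu_2$ and $\mu$ are parallel to $x_1\times x_2$. This gives
\[
|I|=|\mu|\,\frac{|\det(x_1,x_2,e)|}{|x_1\times x_2|}>\delta\eta,
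\]
and $f'(I)=\pm1$. Moreover $\mu$ is not parallel to $e$, since $\mu\perp x_1$
and $\la x_1,e\ra\ne0$. From $g\mu=\mu$ we get $R_e(h\pm s)\mu=\mu$, so that
$h\pm s\in2\pi\Z$ and $g=R_\mu(s)$. This rotation moves $(x_j,p_j)$ in the same
way as $\phi_j^{s}$ or $\phi_j^{-s}$. Hence $\tau_j\in\pm s+2\pi\Z$.
\end{proof}

\subsection{Two 3-spheres}
In Lemma \ref{lem:two2} the function $f$ depends on $K$. On $S^3$ one function
serves for the whole complement of $Z_1$, because the group generated by
$\xi=\diag(i,i\sqrt2)$ is not periodic.

Let $\pm i\lambda_1,\pm i\lambda_2$, with $\lambda_1\ge\lambda_2\ge0$, be the
eigenvalues of $\mu=\mu_1+\mu_2\in\mathfrak{so}(4)$. Normalize the norms of the
self-dual and anti-self-dual parts so that $|\mu_j^\pm|=J_j$. Then $|\mu^+|$
and $|\mu^-|$ are the numbers $\lambda_1\pm\lambda_2$ in some order, and the
triangle inequality gives
\[
\lambda_1-\lambda_2\ge|J_1-J_2|.
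\]
Where $J_1\ne J_2$ the function $\lambda_1$ is therefore smooth, and the
eigenvalues $\pm i\lambda_1$ determine an oriented plane $P$. The flow of
$\lambda_1$ acts by the map $R_P(s)$ which rotates $P$ through the angle $s$
and fixes $P^\perp$ pointwise. Let $I=\sum_j\la\xi x_j,p_j\ra$ be the momentum
of $\xi$, and put
\begin{equation}\label{eq:w3}
w=\lambda_1+I^2 .
\end{equation}
This function is even, and its flow is
\begin{equation}\label{eq:g3}
\phi_w^s(z)=gz,\qquad g=e^{h\xi}R_P(s),\qquad h=2Is .
\end{equation}

Let $\T$ be the group of matrices $\diag(e^{i\alpha},e^{i\alpha'})$. We call
$\C\times0$ and $0\times\C$ the \emph{coordinate planes}.

\begin{lemma}\label{lem:torus}
If $b\in\T$ preserves an oriented real plane which is not a coordinate plane,
then $b=e^{\alpha\cJ}$, where $\cJ$ is one of the two complex structures
$\diag(i,\pm i)$. If in addition $b\ne\pm1$, then every $b$-invariant plane is
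a complex line for $\cJ$.
\end{lemma}

\begin{proof}
Suppose that $\alpha'\not\equiv\pm\alpha$ modulo $2\pi$. The restrictions of
$b$ to the two coordinate planes have no common eigenvalue, so the given plane
is the sum of an invariant line in each of them. This forces
$b=\pm\diag(1,-1)$, which reverses the orientation of the plane. Hence
$\alpha'\equiv\pm\alpha$. If $b\ne\pm1$, then $\cJ$ is a real linear
combination of $b$ and the identity.
\end{proof}

\begin{lemma}\label{lem:two3}
Let $\Gamma=\pi\,\Q(\sqrt2)$, and let $w$ be given by \eqref{eq:w3}. Suppose
that $z$ lies over the complement of $Z_1$, that $J_1\ne J_2$, and that
\[
\phi_1^{\tau_1}\phi_2^{\tau_2}\phi_w^s(z)=z .
\]
Then $s$, $\tau_1$ and $\tau_2$ belong to $\Gamma$.
\end{lemma}

\begin{proof}
The rotation $g$ in \eqref{eq:g3} satisfies \eqref{eq:return} and
\eqref{eq:fixed}. Both $g$ and $R_P(s)$ commute with $\mu$. So does $e^{h\xi}$,
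which therefore preserves the oriented planes $P$ and $P^\perp$.

We first note what the last two factors in \eqref{eq:Z1} mean. They imply that
all $u_j$ and $v_j$ are nonzero. For $\cJ=\diag(i,\pm i)$, let $\Pi_j$ be the
orthogonal projection onto the $\cJ$-complex line through $x_j$. As a Hermitian
matrix for $\cJ$, its off-diagonal entry is $u_j\bar v_j$ or $u_jv_j$,
according to the sign. These entries for $j=1$ and $j=2$ are linearly
independent over $\R$. Hence
\begin{equation}\label{eq:offdiag}
\text{$c_1\Pi_1+c_2\Pi_2$, with $c_j\in\R$, preserves the coordinate planes
only if $c_1=c_2=0$.}
\end{equation}
In particular $x_1$ and $x_2$ do not lie on the same $\cJ$-complex line.

\smallskip\noindent\emph{Case 1: $P$ is a coordinate plane.}
Then $g\in\T$, and $\mu$ preserves both coordinate planes. Suppose that
$g\ne\pm1$. Then $g$ fixes neither $x_j$, so both $\mu_j$ are nonzero. Their
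planes are not coordinate planes, and by Lemma \ref{lem:torus} both are complex
lines for the same $\cJ$. Thus $\mu=\cJ(\pm J_1\Pi_1\pm J_2\Pi_2)$, which
contradicts \eqref{eq:offdiag}.

We conclude that $g=\pm1$. One of the two angles $h$, $\sqrt2h$ then lies in
$\pi\Z$, and the other one lies in $\pm s+\pi\Z$. It follows that $s\in\Gamma$.
Also $\tau_1,\tau_2\in\pi\Z$.

\smallskip\noindent\emph{Case 2: $P$ is not a coordinate plane.}
Lemma \ref{lem:torus} gives $\sqrt2h\equiv\pm h$ modulo $2\pi$, and so
$h\in\Gamma$. The map $g$ rotates $P$ through an angle $s\pm h$, and $P^\perp$
through an angle $\pm h$.

Suppose that $s\notin\Gamma$. The eigenvalues of $g$ on $P$ are then not real,
and they differ from those on $P^\perp$. So $P$ and $P^\perp$ are the only
$g$-invariant planes, and all fixed vectors of $g$ lie in $P^\perp$. By
\eqref{eq:fixed} each pair $(x_j,p_j)$ lies in $P$ or in $P^\perp$. Since
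$\la x_1,x_2\ra\ne0$, both pairs lie in the same plane. Since $\mu$ does not
vanish on $P$, this plane is $P$. Thus $\mu$ is a nonzero multiple of
$x_1\wedge x_2$, and $I$ is a nonzero multiple of $\la\xi x_1,x_2\ra$. By
\eqref{eq:Z1} we have $h=2Is\ne0$, and hence $e^{h\xi}\ne\pm1$. Now Lemma
\ref{lem:torus} says that $P$ is a $\cJ$-complex line. It contains both $x_1$
and $x_2$, a contradiction.

Therefore $s\in\Gamma$, and both rotation angles of $g$ lie in $\Gamma$. If
$J_j>0$, then $g$ rotates the plane of $\mu_j$ through $-\tau_j$, so that
$\tau_j\in\Gamma$. If $J_j=0$, then $\tau_j=0$.
\end{proof}

\subsection{Six 2-spheres}
With more factors one can combine two precessions whose rates have an irrational
ratio, and then there are no returns at all. We keep the notation $y_j$ from
\S\ref{sec:two2}, and write
\[
J=(J_1,\dots,J_6),\qquad
\phi^\tau=\phi_1^{\tau_1}\cdots\phi_6^{\tau_6},\qquad
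I=\sum_{j=1}^6\la\mu_j,e\ra .
\]
The rotation $R_e(h)$ now acts on all six factors. Outside $Z_3$ no $x_j$ is
parallel or orthogonal to $e$. By \eqref{eq:y} we then have, for every $j$,
\begin{equation}\label{eq:axis}
R_e(h)y_j=y_j\quad\Longrightarrow\quad h\in2\pi\Z .
\end{equation}

\begin{lemma}\label{lem:six}
Let $K\subset(S^2)^6\setminus Z_3$ be compact, and let $J^*\in[0,\infty)^6$ be
a unit vector whose nonzero entries are distinct. There are a neighborhood $W$
of $J^*$ and a smooth even function $w$ on $\{J\in W\}$, which Poisson commutes
with $I$ and all $J_j^2$, such that
\begin{equation}\label{eq:six}
\phi^\tau R_e(h)\phi_w^s(z)=z
\end{equation}
has no solution with $s\ne0$, $J(z)\in W$, and $z$ over $K$.
\end{lemma}

\begin{proof}
The set $Z_3$ is invariant under permutations, so we may relabel the factors.

\smallskip\noindent\emph{Case 1: $J^*$ has at least two nonzero entries.}
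Say $J_1^*,J_3^*>0$. Then $J_1^*\ne J_2^*$ and $J_3^*\ne J_4^*$. Choose $W$ and
$\delta>0$ so that $|J_1-J_2|>\delta$ and $|J_3-J_4|>\delta$ on $W$. Let
$w_{12}$ and $w_{34}$ be the functions which Lemma \ref{lem:two2} provides for
these two pairs of factors and the corresponding projections of $K$. Put
\[
w=w_{12}+\sqrt2\,w_{34}.
\]
Its flow does not move the fifth factor, so \eqref{eq:six} and \eqref{eq:axis}
give $h\in2\pi\Z$. By Lemma \ref{lem:two2} both $s$ and $\sqrt2s$ lie in
$\Q\pi$. Hence $s=0$.

\smallskip\noindent\emph{Case 2: $J^*=(1,0,\dots,0)$.}
Put $\nu=\mu_1+\mu_2+\mu_3$ and $\nu'=\nu+\mu_4+\mu_5$. For small $W$ these
vectors do not vanish, and we set
\[
w=|\nu|+\sqrt2\,|\nu'| .
\]
The two terms Poisson commute; they generate the bending flows of \cite{KM}.
The map $\phi_w^s$ acts by $R_{\nu'}(\sqrt2s)R_\nu(s)$ on the first three
factors, by $R_{\nu'}(\sqrt2s)$ on the next two, and trivially on the sixth.
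Again \eqref{eq:six} gives $h\in2\pi\Z$.

Let $x\in K$, let $1<j<k$, and let $n$ be a unit vector orthogonal to $x_1$.
Then $n$ is parallel to neither $x_j$ nor $x_k$, since
$\la x_1,x_j\ra\la x_1,x_k\ra\ne0$. It is not orthogonal to both of them, since
$\det(x_1,x_j,x_k)\ne0$. By compactness there is an $\eta>0$ such that the same
is true whenever $|\la n,x_1\ra|<\eta$. By \eqref{eq:y}, the vectors $y_j$ and
$y_k$ cannot both be parallel to such an $n$. If $W$ is small enough, this
applies to $n=\nu/|\nu|$ and $n=\nu'/|\nu'|$, because both are close to
$\mu_1$.

Now $R_{\nu'}(\sqrt2s)$ fixes $y_4$ and $y_5$, so it is the identity. Then
$R_\nu(s)$ fixes $y_2$ and $y_3$, so it is the identity too. Both $s$ and
$\sqrt2s$ lie in $2\pi\Z$, and $s=0$.
\end{proof}

\section{Construction of the metrics}

In each of the following proofs we first choose a Riemannian Hamiltonian $H_0$
which is as close as we like to that of the product metric, and then perturb
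$H_0$.

\subsection{Proof of Theorem \ref{thm:1}}\label{sec:proof1}
Choose $\rho$ near $1$ with $\rho^2$ irrational, and let
\[
a=(J_1,\rho J_2),\qquad H_0=|a|,\qquad K=(S^3\times S^3)\setminus Z_1.
\]
Then $\Phi^t=\phi_1^{t_1}\phi_2^{\rho t_2}$. A geodesic with direction $\omega$
can only be closed if $\omega_1$ and $\rho\omega_2$ are linearly dependent over
$\Q$. These directions form a countable set $\cR$.

If $J_1=J_2$, then $(\omega_1,\rho\omega_2)$ is proportional to $(1,\rho^2)$,
so that $\omega\notin\cR$. Every point of $\cR$ therefore has a neighborhood
$V$ with $J_1\ne J_2$ on $\cA_V$. By Lemma \ref{lem:two3} every return $(s,t)$
of the function \eqref{eq:w3} over $K$ satisfies $s,t_1,\rho t_2\in\Gamma$.
Since $\Gamma$ is countable, this function is a detuning over $K$, and
Proposition \ref{prop:main} applies.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:2}}
Let $K_0=(S^2\times S^2)\setminus U$ and $K=T^d\times K_0$. Choose $\rho$ as
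above, and a small $\theta\in\R^d$ for which $1,\theta_1,\dots,\theta_d$ are
linearly independent over $\Q$. Let $p_0\in\R^d$ be the momentum on $T^d$, let
$I=\la\mu_1+\mu_2,e\ra$, and put
\[
q=p_0+I\theta,\qquad a=(J_1,\rho J_2,|q|),\qquad H_0=|a| .
\]
If $d=0$ the third action is omitted. The squares of these actions Poisson
commute, and $H_0^2$ is positive definite.

The flow of $|q|$ for time $t_3$ translates $T^d$ by $t_3q/|q|$, and it applies
the rotation $R_e(t_3\la\theta,q\ra/|q|)$ to both spheres. Thus the torus
coordinate comes back to its initial value only if there is an $l\in\Z^d$ with
$|t_3|=2\pi|l|$, for which $\Phi^t$ acts on the spheres by
\begin{equation}\label{eq:holonomy}
\phi_1^{t_1}\phi_2^{\rho t_2}R_e(h),\qquad h=2\pi\la\theta,l\ra .
\end{equation}

Consider a closed geodesic of $H_0$ which meets $K$, so that $\Phi^t(z)=z$ with
$t=T\omega$ and $z$ over $K$. Then $R_e(h)$ fixes $y_1$. By \eqref{eq:Z2} and
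\eqref{eq:y} the vector $y_1$ is not parallel to $e$. Hence $h\in2\pi\Z$, which
forces $l=0$. So $\omega_3=0$, and $\omega_1$, $\rho\omega_2$ are linearly
dependent over $\Q$. Let $\cR$ be the countable set of these directions.

As in \S\ref{sec:proof1}, each point of $\cR$ has a neighborhood $V$ such that
$|J_1-J_2|>\delta$ on $\cA_V$, for some $\delta>0$. Let $w$ be the function
\eqref{eq:w2} which Lemma \ref{lem:two2} provides for $K_0$ and $\delta$. It
Poisson commutes with $J_1^2$, $J_2^2$ and $q$, and its flow does not move the
torus coordinate. By \eqref{eq:holonomy} and Lemma \ref{lem:two2}, each return
$(s,t)$ of $w$ over $K$ satisfies
\[
|t_3|=2\pi|l|,\qquad s,\ t_1,\ \rho t_2\in\Q\pi+\Q\pi\la\theta,l\ra
\]
for some $l\in\Z^d$. There are only countably many such pairs. Hence $w$ is a
detuning over $K$, and Proposition \ref{prop:main} applies.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:3}}
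Let $K=(S^2)^6\setminus U$. By the bumpy metric theorem \cite{Anosov}, the
Riemannian metrics whose closed geodesics are all nondegenerate are $C^\infty$
dense. We may therefore assume that $N$ has only countably many closed
geodesics.

A prime closed geodesic $\gamma$ contains an arc which it traverses only once,
so $\theta\mapsto\int_\gamma\theta$ is a nonzero continuous functional on the
smooth one-forms of $N$. By Baire's theorem there are arbitrarily small
one-forms $\theta$ with
\begin{equation}\label{eq:theta}
\int_\gamma\theta\notin\Q\pi\quad\text{for every closed geodesic $\gamma$ of
$N$.}
\end{equation}
Choose $c_1,\dots,c_6$ near $1$ with $c_i/c_j$ irrational for $i\ne j$. With
$p_0$ denoting the momentum on $N$, put
\[
H_0^2=|p_0+I\theta|^2+\sum_{j=1}^6c_jJ_j^2 .
\]

Let $\cR$ be the countable set of unit vectors $J^*\in[0,\infty)^6$ for which
$(c_1J_1^*,\dots,c_6J_6^*)$ is proportional to an integer vector. The nonzero
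entries of such a $J^*$ are distinct. We apply Lemma \ref{lem:six} at each
point of $\cR$, and then Lemma \ref{lem:bumps} with $r=6$. This gives functions
$\beta_k$ and $w_k$. Write $(x,p)$ for the variables in $T^*(S^2)^6$, and
define
\[
D_k=e^{-1/|J|^2}\,\beta_k(J/|J|)\,w_k(x,p/|J|),
\]
with $D_k=0$ where $J=0$ or $\beta_k(J/|J|)=0$. The product of the last two
factors is smooth for $p\ne0$ and homogeneous of degree zero in $p$. Hence
$D_k$ is smooth, and it vanishes to infinite order at $J=0$. If the numbers
$\eps_k>0$ are small enough, then
\[
H=H_0+\sum_k\eps_kD_k
\]
is smooth, even, and as close to $H_0$ in $C^\infty(\cA)$ as we wish. Its flow
preserves $J$. Suppose that it has a periodic orbit on $H^{-1}(1)$, of period
$T>0$, which starts over $N\times K$. Let $z$ be the component of the initial
point in $T^*(S^2)^6$.

\smallskip\noindent\emph{Case 1: $J=0$.}
Then $I=0$ and $dH=dH_0$ along the orbit. Its projection to $N$ is a closed
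geodesic $\gamma$, and during one period the points $x_j$ are rotated by
$R_e(\int_\gamma\theta)$. This contradicts \eqref{eq:axis} and
\eqref{eq:theta}.

\smallskip\noindent\emph{Case 2: $J\ne0$, and all $\beta_k(J/|J|)$ vanish.}
Again $dH=dH_0$ along the orbit, so $\phi^\tau R_e(h)z=z$ for some $h$, with
$\tau_j=Tc_jJ_j$. By \eqref{eq:axis} we have $h\in2\pi\Z$, and then all
$\tau_j$ lie in $2\pi\Z$. Thus $J/|J|\in\cR$, contrary to the choice of the
$\beta_k$.

\smallskip\noindent\emph{Case 3: $J\ne0$, and $\beta_k(J/|J|)>0$ for some $k$.}
Let $\lambda$ be the value of $|J|$ on the orbit, and let
$\tilde w(x,p)=w_k(x,p/\lambda)$. Along the orbit, the component of $X_H$ in
$T^*(S^2)^6$ has the form
\[
b_0X_I+\sum_{J_j>0}b_jX_{J_j}+\sigma X_{\tilde w},\qquad
\sigma=\eps_ke^{-1/\lambda^2}\beta_k(J/\lambda)>0,
\]
where the coefficients $b_j$ may depend on time. These vector fields commute,
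and therefore
\[
\phi^\tau R_e(h)\phi_{\tilde w}^{\sigma T}(z)=z
\]
for some $\tau$ and $h$. The scaling $(x,p)\mapsto(x,p/\lambda)$ commutes with
$\phi^\tau$ and $R_e(h)$, and it conjugates $\phi_{\tilde w}^s$ to
$\phi_{w_k}^{s/\lambda}$. We obtain a solution of \eqref{eq:six} over $K$ with
$s=\sigma T/\lambda\ne0$, which contradicts Lemma \ref{lem:six}.

\smallskip
Hence no closed geodesic of $F_H$ meets $N\times K$.\hfill$\square$

\end{document}
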